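\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{(O\arabic{assumption})}
\setlist[enumerate]{label={\rm(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\pf}{pf}

\title{The first-passage problem for the Langevin process\\ in a harmonic potential is integrable}
\author{Claude}
\date{Autonomous unpublished manuscript}

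\begin{document}
\maketitle

\begin{abstract}
We solve the first-passage problem for the damped harmonic oscillator driven by white noise, for every positive friction and frequency and every position of the barrier. The trace of the absorbed semigroup is encoded in one meromorphic function, whose rightmost pole gives the exit rate. We characterize this function as the unique solution of a scalar difference equation, which is a reduction of the lattice Korteweg--de Vries equation. The absorbed transition density then follows from a scalar linear Volterra equation and a quadrature. With two barriers, a matrix form of the difference equation holds. For the Kolmogorov operator on an interval it leads to Painlevé III: the eigenvalues are simple and are given by the zeros and poles of an explicit transcendent. This also identifies the small ball constant of integrated Brownian motion.
\end{abstract}

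\section{Introduction and motivation}

A particle of unit mass, tied to the origin by a spring and immersed in a heat bath, follows the Langevin process
\begin{equation}\label{eq:sde}
\left\{\begin{aligned}
&\mathrm dq_t=p_t\dd t,\\
&\mathrm dp_t=-\omega^2q_t\dd t-\gamma p_t\dd t+\sqrt2\dd B_t,
\end{aligned}\right.
\end{equation}
where $\omega$ is the frequency and $\gamma$ the friction. The intensity of the noise has been fixed by a choice of the unit of length. We study the first time $\tau$ at which the position leaves an interval $\mathcal O$, that is, the process absorbed at the boundary of the cylinder $D=\mathcal O\times\R$. This is the simplest model with inertia for the exit from a metastable state. It is also the basic model of failure in random vibration~\cite{Cra}, and an instance of Rice's level crossing problem~\cite{Rice}.

The qualitative theory of absorbed Langevin processes is now well developed. For smooth forces and bounded domains, Lelièvre, Ramil and Reygner constructed the absorbed transition density~\cite{LRR}, the quasi-stationary distribution and the exit rate $\lambda_0$~\cite{LRR2}. The loss of regularity at the singular set, where the velocity is tangent to the boundary, was analyzed in~\cite{HJV} and, in a sharp form, in~\cite{KW1,KW2}.

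Computing these objects is a different matter, even for~\eqref{eq:sde}. The first-passage problem with inertia is among the open questions which close the 1945 survey of Wang and Uhlenbeck~\cite{WU}. McKean~\cite{McK} solved it on a half-line for $\gamma=\omega=0$. A change of time gives the case $\gamma^2=16\omega^2/3$ with the barrier at the bottom of the well~\cite{Wong}. Marshall and Watson~\cite{MW} treated constant forces by the Wiener--Hopf method, which needs translation invariance. For the other oscillators we know only of approximations and numerical computations, see~\cite{Arch} for a recent account. On a bounded interval with $\gamma=\omega=0$, the mean exit time is explicit~\cite{FR,MP}, whereas $\lambda_0$ was obtained by solving an integral equation numerically~\cite{Bur97,Bur16}.

The purpose of this work is to show that the problem is integrable. We obtain:
\begin{enumerate}
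\item for one barrier and all $\gamma,\omega>0$, a scalar difference equation whose unique solution determines the exit rate and the trace of the absorbed semigroup;
\item in the same setting, the absorbed transition density, hence the law of $\tau$ from any initial point;
\item for two barriers, a matrix difference equation and, when $\gamma=\omega=0$, the whole spectrum in terms of a Painlevé III transcendent.
\end{enumerate}
The solution is exact in the sense customary for integrable systems: the boundary value problem in phase space is replaced by closed equations in one variable. We do not claim a formula in terms of classical special functions.

The mechanism is the following. Equation~\eqref{eq:sde} has four ladder operators. They preserve the absorbing boundary condition, because solutions are flat on the outgoing boundary, and they only worsen the singularity at the singular set. Since solutions with a given order of singularity form a finite-dimensional space, linear relations must hold, and their compatibility is a nonlinear equation. This strategy comes from the work of Sato, Miwa and Jimbo on the Dirac equation with branch points~\cite{SMJ}. To our knowledge it has not been used for kinetic boundary value problems. For a Painlevé equation in a different persistence problem, see~\cite{DC}.

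\medskip
\textbf{Outline.} The results are stated in Section~\ref{sec:main}. Section~\ref{sec:sing} constructs the singular solutions, and Section~\ref{sec:trace} relates them to the trace. The difference equations are derived in Section~\ref{sec:diff}. Section~\ref{sec:dens} deals with the transition density and Section~\ref{sec:P3} with Painlevé III.

\medskip
\textbf{Notation.} We write $x=(q,p)$, $y=(q',p')$, $x^*=(q,-p)$ and $u^*(x)=u(x^*)$. The boundary $\partial D$ is split into $\Gamma^+$, $\Gamma^-$ and $\Gamma^0$, where the velocity is respectively outgoing, incoming and zero. We set
\[
\alpha=\frac\gamma2,\qquad \beta=\sqrt{\alpha^2-\omega^2}\in\R\cup\mathrm i\R,\qquad A=\gamma^2-2\omega^2=2(\alpha^2+\beta^2),
\]
\[
\sh_\kappa(t)=\frac{\sinh\kappa t}{\kappa},\qquad \Delta_\kappa F(z)=\frac{F(z+\kappa)-F(z-\kappa)}{2\kappa},
\]
with $\sh_0(t)=t$ and $\Delta_0F=F'$. The Laplace transform of $g$ is $\widehat g$. Hadamard's finite part is denoted by $\pf$: if $g(s)=cs^{-3/2}+O(s^{-1/2})$, then $\pf\int_0^tg=\lim_{\delta\to0}(\int_\delta^tg-2c\delta^{-1/2})$. A superscript, as in $n^a$, indicates that the left endpoint of $\mathcal O$ is placed at $a$.

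\section{Main results}\label{sec:main}

\subsection{The overdamped process}

For comparison, consider first $\mathrm d\overline q_t=-k\overline q_t\dd t+\sqrt2\dd B_t$, with $k>0$, and its exit time $\overline\tau$ from $(h,\infty)$. It is classical that
\[
\E_q[\ee^{-z\overline\tau}]=\frac{\Psi_z(q)}{\Psi_z(h)},\qquad \Psi_z(q)=\int_0^\infty v^{z/k-1}\ee^{-qv-v^2/2k}\dd v.
\]
The eigenvalues of the absorbed generator are the poles of $R(z)=-\partial_h\log\Psi_z(h)$, and an integration by parts gives
\[
R(z)\big(R(z+k)+kh\big)=z.
\]
With inertia there is no ordinary differential equation in $q$ to start from. We shall see that the last identity nevertheless has an exact counterpart.

\subsection{Exit rate and trace for one barrier}

We work under one of the following assumptions.
\begin{assumption}\label{O1} $\mathcal O=(h,\infty)$ with $h\in\R$, and $\gamma,\omega>0$.\end{assumption}
\begin{assumption}\label{O2} $\mathcal O=(h_1,h_2)$ is bounded, and $\gamma,\omega\ge0$.\end{assumption}
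Let $X_t=(q_t,p_t)$ and $P^D_tf(x)=\E_x[f(X_t);\tau>t]$. We denote by $\mathrm p^D_t(x,y)$ the density of this semigroup, and by $\mathrm p_t(x,y)$ the Gaussian transition density of~\eqref{eq:sde}. The next statement is standard, see~\cite{LRR2} for bounded domains. A short proof is given in Section~\ref{ss:sym}.

\begin{proposition}[Discrete spectrum]\label{prop:spec}
For $t>0$, $P^D_t$ is of trace class on $\mathrm L^2(D,\ee^{-\alpha(p^2+\omega^2q^2)}\mathrm dx)$. Let $-\Sigma$ be the spectrum of its generator. The set $\Sigma$ contains a simple eigenvalue $\lambda_0>0$, its other elements have larger real parts, and $\PP_x(\tau>t)\sim c(x)\ee^{-\lambda_0t}$ as $t\to\infty$, with $c(x)>0$ on $D$.
\end{proposition}

For $\eta\in\R$, let $\mathcal N_\eta$ be the class of functions which, on some right half-plane, have the form
\[
\tfrac23(z+\eta^2)^{3/2}+\widehat g(z),\qquad\text{with }|g(t)|\le Ct^{-1/2}\ee^{Ct}\text{ for some }C.
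\]
Under~\ref{O1}, set $\eta=\omega^2h/2$ and
\begin{equation}\label{eq:defN}
n(t)=-\frac{\ee^{-\alpha t}}{t}\,\partial_h\Tr P^D_t,\qquad
N(z)=\frac23(z+\eta^2)^{3/2}+\int_0^\infty\ee^{-zt}\Big(n(t)-\frac{\ee^{-\eta^2t}}{2\sqrt\pi\,t^{5/2}}\Big)\mathrm dt .
\end{equation}
Thus $N$ is the Laplace transform of the finite part of $n$.

\begin{theorem}[Difference equation]\label{thm:one}
Let Assumption~\ref{O1} hold.
\begin{enumerate}
\item $N$ is the unique element of $\mathcal N_\eta$ such that
\begin{equation}\label{eq:kdv}
\big(\Delta_\beta N(z)+\eta\big)\big(\Delta_\alpha N(z)-\eta\big)=z .
\end{equation}
\item $N$ extends to a meromorphic function on $\mathbb C$, with poles in $-\alpha-\Sigma$. Its rightmost pole is $-\alpha-\lambda_0$.
\item $n$ is real-analytic on $(0,\infty)$ and $\Tr P^D_t=t\ee^{\alpha t}\int_h^\infty n^a(t)\dd a$. For small $t$, $2\sqrt\pi\,t^{5/2}n(t)$ is the sum of a convergent series $\sum_{j\ge0}c_jt^{j/2}$. Its coefficients are $c_0=1$, $c_1=0$, and the following ones are determined successively by $\sum_{i+j=k}u_iw_j=0$, $k\ge2$, where $u_1=-\eta$, $w_1=\eta$ and
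\[
(u_j,w_j)=-\frac{\Gamma(\frac{j-1}2)}{2\sqrt\pi}\sum_{0\le l\le j/4}\frac{c_{j-4l}}{(2l+1)!}\,(\alpha^{2l},\beta^{2l}),\qquad j\ne1 .
\]
\end{enumerate}
\end{theorem}

For instance,
\[
n(t)=\frac{\ee^{-\eta^2t}}{2\sqrt\pi\,t^{5/2}}\Big(1-\frac{A}{24}t^2-\frac{\sqrt\pi\,\omega^2\eta}{24}t^{5/2}+\cdots\Big).
\]
The number $\lambda_0$ is also the persistence exponent, at level $h$, of the stationary Gaussian process associated with~\eqref{eq:sde}.

\begin{remark}[Lattice KdV equation and special cases]
Put $v_{j,k}=N(z+j(\alpha+\beta)+k(\alpha-\beta))$, and add a linear function of $(j,k)$ to absorb $\eta$. For $\beta\neq0$, \eqref{eq:kdv} says that $(v_{j+1,k+1}-v_{j,k})(v_{j+1,k}-v_{j,k+1})$ is an affine function of $(j,k)$. This is a non-autonomous form of the lattice potential KdV equation~\cite{NC}.
\begin{enumerate}
\item For $\gamma=2$, $\omega^2=3/4$ and $h=0$, the solution is $N(z)=\frac23\Gamma(z+\frac54)/\Gamma(z-\frac14)$. We recover the exponent $\lambda_0=1/4$ of McKean and Wong.
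\item For $\gamma=3$ and $\omega^2=2$, the function $W=\Delta_{1/2}N+h$ solves the first discrete Painlevé equation $W(z)\,(W(z+1)+W(z)+W(z-1)-6h)=3z$.
\item At critical damping $\gamma=2\omega$, we get $(N'(z)+\eta)(N(z+\omega)-N(z-\omega)-2\omega\eta)=2\omega z$.
\end{enumerate}
\end{remark}

\subsection{Transition density for one barrier}

Let $\mathcal J$ be the space of solutions of $f''''-Af''+\omega^4f=0$. For $t>0$, let $f_t\in\mathcal J$ be the elementary function defined by
\[
f_t(0)=f_t(t)=f_t'(t)=0,\qquad f_t'(0)=1.
\]
It exists and is unique, because an element of $\mathcal J$ with double zeros at $0$ and $t$ satisfies $\int_0^t|f''+\gamma f'+\omega^2f|^2=0$. Set
\[
\ell_t(x)=-\tfrac12\big[f_t''(t)p+f_t'''(t)q+(A-f_t'''(0))h\big],\qquad
S(x)=\tfrac\alpha2(p^2+\omega^2q^2)+\tfrac{\omega^2}2qp .
\]

\begin{theorem}[Absorbed transition density]\label{thm:dens}
Let Assumption~\ref{O1} hold. For each $x\in D$, the equation
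\begin{equation}\label{eq:volterra}
\pf\int_0^tf_t(s)\,n(s)\,m(t-s,x)\dd s=\ell_t(x)\,m(t,x),\qquad t>0,
\end{equation}
has a unique solution $m(\cdot,x)\in\mathcal C^1([0,\infty))$ such that, with $\bar q=q-h$,
\begin{equation}\label{eq:small}
m(t,x)\underset{t\to0}{\sim}\frac{3\sqrt{2\bar q}}{2\pi t^3}\exp\Big(-\frac{3\bar q^2}{t^3}-\frac{3\bar qp}{t^2}-\frac{p^2+\frac3{10}A\bar q^2}{t}-\frac{A\bar qp}{20}\Big).
\end{equation}
For almost every $(t,x,y)\in(0,\infty)\times D\times D$,
\begin{equation}\label{eq:recon}
\mathrm p^D_t(x,y)=\mathrm p_t(x,y)-\ee^{\alpha t+S(x)-S(y)}\int_{-\infty}^h\int_0^tm^a(s,x)\,m^a(t-s,y^*)\dd s\dd a .
\end{equation}
\end{theorem}

Since $\mathrm p^D$ is continuous, this determines it everywhere, together with $\PP_x(\tau>t)=\int_D\mathrm p^D_t(x,y)\dd y$.

\subsection{Two barriers and the third Painlevé equation}

Set $\epsilon_1=1$, $\epsilon_2=-1$, $\eta_i=\epsilon_i\omega^2h_i/2$, $\mathsf E=\mathrm{diag}(\epsilon_i)$ and $\boldsymbol\eta=\mathrm{diag}(\eta_i)$.

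\begin{theorem}[Matrix difference equation]\label{thm:two}
Under Assumption~\ref{O2}, there is a symmetric $2\times2$ matrix $N$ of meromorphic functions on $\mathbb C$ such that
\begin{equation}\label{eq:matrix}
(\Delta_\beta N+\boldsymbol\eta)\,\mathsf E\,(\Delta_\alpha N-\boldsymbol\eta)=z\,\mathsf E .
\end{equation}
The entry $N_{ii}\in\mathcal N_{\eta_i}$ is given by~\eqref{eq:defN}, with $\eta_i$ in place of $\eta$ and the derivative taken as $h_i$ moves inwards. The entry $N_{12}$ is the Laplace transform of a positive measure. Each entry has its poles in $-\alpha-\Sigma$, and has a simple pole with positive residue at $-\alpha-\lambda_0$.
\end{theorem}

We do not prove a uniqueness statement for~\eqref{eq:matrix} in general. For the problem studied in~\cite{HJV}, however, the solution can be identified completely.

\begin{theorem}[Spectrum of the Kolmogorov operator on an interval]\label{thm:P3}
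Let $\gamma=\omega=0$ and $\mathcal O=(0,1)$. Let $w$ be the solution, holomorphic at $0$, of the Painlevé III equation
\begin{equation}\label{eq:P3}
\Big(\frac{zw'}{w}\Big)'=\frac32\Big(w-\frac zw\Big),\qquad w(0)=12^{1/3}\,\frac{\Gamma(2/3)^2}{\Gamma(1/3)^2}.
\end{equation}
Then $w$ is meromorphic on $\mathbb C$, and $\lambda\in\Sigma$ if and only if $-\lambda$ is a zero or a pole of $w$. All eigenvalues are algebraically simple, and $-\lambda_0$ is the zero of $w$ closest to the origin. Moreover,
\begin{equation}\label{eq:ball}
\lim_{\varepsilon\to0}\varepsilon^{2/3}\log\PP\Big(\sup_{t\le1}\Big|\int_0^tB_s\dd s\Big|<\varepsilon\Big)=-\frac{\lambda_0}2 .
\end{equation}
\end{theorem}

The existence of the limit~\eqref{eq:ball} is due to Khoshnevisan and Shi~\cite{KS}, who did not determine its value. As a check, which plays no role in the proofs, the first eleven Taylor coefficients of $\log w$ give $\lambda_0\approx1.3904$. This is the value found numerically by Burkhardt~\cite{Bur97,Bur16} in his computation of the free energy of a confined semiflexible polymer.

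\section{Singular solutions of the kinetic Fokker-Planck equation}\label{sec:sing}

In Sections~\ref{sec:sing}--\ref{sec:diff} the two assumptions are treated together. Under~\ref{O1} we put $h_1=h$ and $h_2=\infty$, and the indices of the barriers only take the value $1$.

\subsection{A symmetric form of the semigroup}\label{ss:sym}

Let
\[
\cK=p\partial_q+\partial_p^2,\qquad V=\tfrac A4p^2+\tfrac{\omega^4}4q^2,\qquad \cH=\cK-V,\qquad \langle u,v\rangle=\int_Duv^*\dd x .
\]
Let $K_tf(x)=\E_x[\ee^{-\int_0^tV(X_s)\mathrm ds}f(X_t);\tau>t]$, where here $X$ has generator $\cK$. We define its kernel $k_t(x,y)$ pointwise by means of the Gaussian bridges of $X$. This kernel satisfies the Chapman--Kolmogorov relation. It is positive because bridges have full support, and $k_t(x,y)=k_t(y^*,x^*)$ by time reversal. Hence $K_t$ is symmetric for $\langle\cdot,\cdot\rangle$.

Write $\widetilde u=\ee^{\omega^2qp/2}u$, and note that $uv^*=\widetilde u\,\widetilde v^{\,*}$. Girsanov's theorem and Itô's formula give
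\begin{equation}\label{eq:gauge}
P^D_t=\ee^{\alpha t}\ee^{S}K_t\ee^{-S},\qquad
\widetilde{K_tf}(x)=\widetilde\E_x\big[\ee^{-\alpha^2\int_0^tp_s^2\mathrm ds}\widetilde f(X_t);\tau>t\big],
\end{equation}
where under $\widetilde\E$ the process solves~\eqref{eq:sde} without friction.

\begin{proof}[Proof of Proposition~\ref{prop:spec}]
By~\eqref{eq:gauge}, $P^D_t$ is unitarily equivalent to $\ee^{\alpha t}K_t$ on $\mathbb H=\{u:\widetilde u\in\mathrm L^2(D)\}$, where $K_t$ is a contraction semigroup. For fixed $t$, the last expectation in~\eqref{eq:gauge} has a bounded kernel, whose total mass is at most $C\ee^{-c|x|^2}$. Indeed, the noise contributes a Gaussian path independent of $x$, while the noiseless path satisfies $\int_0^tp_s^2\dd s\ge c|x|^2$ under~\ref{O1} and $\sup_{s\le t}|q_s|\ge c|x|$ under~\ref{O2}. So $K_t$ is Hilbert--Schmidt, and $K_t=K_{t/2}^2$ is of trace class. The remaining assertions follow from Jentzsch's theorem on positive kernels, and from $\tau<\infty$ almost surely.
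\end{proof}

Let $G_z=\int_0^\infty\ee^{-zt}K_t\dd t$, with kernel $G_z(x,y)$. It extends meromorphically on $\mathbb H$, with poles at $-\alpha-\Sigma$. Its residue at $-\alpha-\lambda_0$ is $\varphi_0\langle\varphi_0,\cdot\rangle$ for some $\varphi_0>0$. Unless otherwise stated, $\operatorname{Re}z>1$.

\subsection{Behavior at the singular set}

For $q>0$, set $\zeta=p(12q)^{-1/3}$ and
\[
\phi(q,p)=\sqrt6\,(12q)^{1/6}\,\ee^{2\zeta^3/3}\big(\zeta\Ai(\zeta^2)-\Ai'(\zeta^2)\big).
\]
Up to normalization, this is the harmonic function of~\cite{GJW}. Airy's equation gives
\[
\partial_p\phi=\sqrt6\,(12q)^{-1/6}\ee^{2\zeta^3/3}\Ai(\zeta^2)>0,\qquad \cK\phi=0 .
\]
The function $\phi$ is positive, and homogeneous of degree $1/2$ under $(q,p)\mapsto(\lambda^3q,\lambda p)$. By the asymptotics of $\Ai$, it is smooth up to $\{q=0,p\ne0\}$ with $\phi(0,p)=\sqrt{6p_+/\pi}$, and it decays faster than exponentially, with its derivatives, as $\zeta\to-\infty$. The normalization is chosen so that
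\begin{equation}\label{eq:flux}
-\int_\R p\,\partial_q\phi(1,p)\,\phi(1,-p)\dd p=\int_\R(\partial_p\phi)(1,p)\,(\partial_p\phi)(1,-p)\dd p=6\int_0^\infty\frac{\Ai(v)^2}{\sqrt v}\dd v=1,
\end{equation}
see~\cite[\S9.11]{DLMF} for the last integral.

The points of $\Gamma^0$ are $x_i=(h_i,0)$. Put
\[
r_i=|q-h_i|^{1/3}+|p|,\qquad \phi_i(x)=\phi(\epsilon_i(q-h_i),\epsilon_ip),\qquad\psi_i=\epsilon_i\partial_q\phi_i .
\]
We write $u=O_*(r_i^\nu)$ if $\partial_q^j\partial_p^lu=O(r_i^{\nu-3j-l})$ near $x_i$ for all $j,l$. Let $\mathcal D$ be the space of $u\in\mathcal C^\infty(\overline D\setminus\Gamma^0)$ which vanish on $\Gamma^+$, and for which $\widetilde u$ and its derivatives decay faster than any power at infinity.

We use the following standard local estimate. Let $u$ be a bounded solution of $\cK u=cu+f$ near a point of $\overline D\setminus\Gamma^0$, with $c,f$ smooth, and let $u$ tend to $0$ on $\Gamma^+$. Then $u$ is smooth up to the boundary, and its derivatives are controlled by $\|u\|_\infty$ and by derivatives of $c$ and $f$. In the interior this is hypoellipticity~\cite{Hor}. Where $p\neq0$, the equation is parabolic with $\pm q$ as time, $\Gamma^+$ being the initial time and $\Gamma^-$ the final time.

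Expansions of the following kind are known in much greater generality~\cite{KW1,KW2}. We prove the version that we need by observing the position at the zeros of the velocity, an idea which goes back to Sinai~\cite{Sin}.

\begin{lemma}[Expansion at the singular set]\label{lem:exp}
Let $f\in\mathcal C^\infty(\overline D\setminus\Gamma^0)$ have bounded support and be $O_*(r_i^{-1/2})$ for each $i$. Then $u=G_zf$ belongs to $\mathcal D$, solves $(z-\cH)u=f$, and there are numbers $\Lambda_i(u)$ such that
\[
u=\Lambda_i(u)\,\phi_i+O_*(r_i^{3/4}).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1}. We have $|\widetilde f|\le C|p|^{-1/2}$. Under $\widetilde\E_x$, $p_t$ is Gaussian with variance at least $c(t\wedge1)$. Hölder's inequality thus gives
\[
|\widetilde u(x)|\le C\int_0^\infty\ee^{-t}\,\widetilde\PP_x(\tau>t)^{1/3}(t\wedge1)^{-1/4}\dd t.
\]
So $\widetilde u$ is bounded and tends to $0$ on $\Gamma^+$. The function $W=\exp(-\sqrt{1+p^2+\omega^2q^2})$ is invariant under the noiseless flow without friction, and $\partial_p^2W\le W$. Stopping the supermartingale $\ee^{-t}W(X_t)$ on the support of $f$ yields $|\widetilde u|\le CW$.

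By Itô's formula, $G_z(z-\cH)\varphi=\varphi$ for $\varphi\in\mathcal C_c^\infty(D)$. By symmetry, $(z-\cH)u=f$ in the sense of distributions. We now apply the local estimate. At infinity we do so after rescaling boxes whose sides are bounded below by a negative power of $|x|$, which only costs powers of $|x|$. Hence $u\in\mathcal D$.

\medskip\noindent\textbf{Step 2}. Choose coordinates in which $x_i=0$ and $D$ is locally $\{q>0\}$. Let $v=\chi u$, where $\chi$ is a cutoff equal to $1$ near $0$, and let $g=-\cK v$. Both are extended by $0$ to $q\le0$. The function $g$ has bounded support and $|g|\le C|p|^{-1/2}$. In this step $X$ has generator $\cK$ and $\tau$ is its exit time from $\{q>0\}$. Almost surely $\tau<\infty$ and $p_\tau<0$~\cite{McK}. Therefore $v(x)=\E_x\int_0^\tau g(X_t)\dd t$, the absolute convergence being shown by the estimates below.

Let $\sigma$ be the first zero of $p$. The position is monotone between two zeros of $p$, and the Green function of $\partial_p^2$ on a half-line is at most $|p|$. Hence
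\begin{equation}\label{eq:sigma}
v(x)=\E_x[v(q_\sigma,0)]+O(|p|).
\end{equation}
At the inverse local time of $p$ at $0$, the position is a symmetric $1/3$-stable process. Its Green function on the half-line is $c\int_0^{q\wedge b}(q-a)^{-5/6}(b-a)^{-5/6}\dd a$, see~\cite[Theorem VI.20]{Ber}. The compensation formula gives
\[
v(q,0)=c\int_0^q(q-a)^{-5/6}J(a)\dd a,\qquad J(a)=\int_a^\infty(b-a)^{-5/6}\,\overline g(b)\dd b .
\]
Here $\overline g(b)$ is the integral, under Itô's measure, of $\int g(X_t)\dd t$ over one excursion of $p$ starting from $(b,0)$. The occupation measure of Itô's measure is a multiple of the Lebesgue measure, so $\overline g$ is bounded. For large $b$, an excursion meets the support of $g$ only if its area exceeds $b/2$, and its remaining contribution then has bounded mean. So $\overline g(b)=O(b^{-1/3})$ and $J$ is finite. Moreover
\[
|J(a)-J(0)|\le\|\overline g\|_\infty\int_0^\infty\big|(b-a)^{-5/6}1_{b>a}-b^{-5/6}\big|\dd b=Ca^{1/6}.
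\]
It follows that $v(q,0)=\Lambda\phi(q,0)+O(q^{1/3})$ as $q\to0$, for some $\Lambda$. As $v$ is bounded, $|v(q,0)-\Lambda\phi(q,0)|\le Cq^{1/4}$ for all $q>0$.

Now $q_\sigma-q$ has the law of $p^3\xi$, where $\xi>0$ and $\PP(\xi>b)=O(b^{-1/3})$. Thus $\E_x|q_\sigma|^{1/4}\le Cr_i^{3/4}$. Also $\sup_{t\le\sigma}r_i(X_t)^{1/2}$ is integrable, so that $\E_x[\phi(q_\sigma,0);q_\sigma>0]=\phi(x)$ by optional stopping. With~\eqref{eq:sigma}, we obtain $u=\Lambda\phi+O(r_i^{3/4})$.

\medskip\noindent\textbf{Step 3}. The remainder $u-\Lambda\phi_i$ vanishes on $\Gamma^+$, and its image under $z-\cH$ is $O_*(r_i^{-1/2})$. The local estimate, applied after a dilation of $\{r_i\asymp\delta\}$, bounds its derivatives.
\end{proof}

\begin{remark}[Dependence on parameters]\label{rk:param}
All these bounds are locally uniform in $z$ and $h_1$, and $\Lambda_i$ is a locally uniform limit of $u/\phi_i$. Hence the expansion is holomorphic in $z$ and may be differentiated in $z$. The exit time is almost surely continuous in the initial point and in $h_1$, since the process leaves through $\Gamma^+$ \cite[Proposition 2.8]{LRR}. Hence $\Lambda_i(G_zf)$ is continuous in $h_1$, also when $f$ depends continuously on $h_1$ with uniform bounds.
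\end{remark}

\subsection{Green's formula and singular solutions}

\begin{lemma}[Green's formula]\label{lem:green}
Let $u,v\in\mathcal D$ with $u=a_i\psi_i+O_*(r_i^{-9/4})$ and $v=b_i\phi_i+O_*(r_i^{3/4})$ for each $i$. If both integrals converge, then
\[
\langle u,(z-\cH)v\rangle-\langle(z-\cH)u,v\rangle=\sum_ia_ib_i .
\]
\end{lemma}

\begin{proof}
Integrate the identity
\begin{equation}\label{eq:div}
v^*\cH u-u(\cH v)^*=\partial_q(puv^*)+\partial_p(v^*\partial_pu-u\,\partial_pv^*)
\end{equation}
over $D$ minus the boxes $\{|q-h_i|<\delta^3,|p|<\delta\}$. On $\partial D$ we have $uv^*=0$. The flux out of the $i$-th box is $a_ib_i$ times the flux for the pair $(\psi_i,\phi_i)$, up to $O(\delta^{2-9/4+1/2})=o(1)$. For this pair the field is divergence free, so its flux can be computed on the line $\epsilon_i(q-h_i)=1$. It equals $-1$ by~\eqref{eq:flux}.
\end{proof}

Let $\chi_j$ be a cutoff equal to $1$ near $x_j$, and $M_j^0=\chi_j\,\epsilon_j(\partial_q\phi_j-(z+\eta_j^2)\partial_p\phi_j)$. We have $\cK\partial_q\phi_j=0$, $\cK\partial_p\phi_j=-\partial_q\phi_j$ and $V=\eta_j^2+O_*(r_j^2)$. Hence $(z-\cH)M_j^0=O_*(r_j^{-1/2})$. By Lemma~\ref{lem:exp}, the function
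\[
M_j=M_j^0-G_z(z-\cH)M_j^0
\]
belongs to $\mathcal D$, solves $\cH M_j=zM_j$, and satisfies
\begin{equation}\label{eq:M}
M_j(z)=\delta_{ij}\,\epsilon_i\big(\partial_q\phi_i-(z+\eta_i^2)\partial_p\phi_i\big)+N_{ij}(z)\,\phi_i+O_*(r_i^{3/4}).
\end{equation}
This defines holomorphic functions $N_{ij}$. We shall see that, up to additive constants, they are those of Section~\ref{sec:main}.

\begin{proposition}[Singular solutions]\label{prop:M}\leavevmode
\begin{enumerate}
\item For $f\in\mathcal C_c^\infty(D)$, $\Lambda_i(G_zf)=\langle M_i,f\rangle$.
\item If $u\in\mathcal D$ solves $\cH u=zu$ and $u=a_i\psi_i+O_*(r_i^{-9/4})$ for each $i$, then $u=\sum_ia_iM_i$.
\item The functions $z\mapsto M_j(z,x)$, and $N_{ij}$ for $i\ne j$, are completely monotone on $(1,\infty)$. For all $i,j$, $N_{ij}''=2\langle M_i,G_zM_j\rangle$.
\item Each $N_{ij}$ extends meromorphically to $\mathbb C$, with poles in $-\alpha-\Sigma$. It has a simple pole with positive residue at $-\alpha-\lambda_0$.
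\end{enumerate}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:green} with $v=G_zf$ gives $\langle u,f\rangle=\sum_ia_i\Lambda_i(G_zf)$ for $u$ as in (ii). This proves (i) and (ii), and shows that $M_j\ge0$ for real $z$.

For $k\ge1$, $\partial_z^kM_j=O_*(r_i^{-1/2})$ and $(z-\cH)\partial_z^kM_j=-k\partial_z^{k-1}M_j$. The same argument gives $\partial_z^kM_j=-kG_z\partial_z^{k-1}M_j$. Complete monotonicity follows for $M_j$, and then for $N_{ij}=\lim_{x\to x_i}M_j/\phi_i$, $i\neq j$, the limit being taken along $p=0$. Lemma~\ref{lem:green} with $u=M_i$ and $v=\partial_z^2M_j$ gives the formula for $N''_{ij}$.

For (iv), let $\Phi_j=-\partial_zM_j(2)$, which is a nonnegative, nonzero element of $\mathbb H$. The function $v=M_j(z)-M_j(2)+(z-2)\Phi_j$ has no singular part and solves $(z-\cH)v=(z-2)^2\Phi_j$. As above, $v=(z-2)^2G_z\Phi_j$. Lemma~\ref{lem:green} with $u=M_i(z)$ gives
\[
N_{ij}(z)-N_{ij}(2)-(z-2)N_{ij}'(2)=(z-2)^2\langle M_i(z),\Phi_j\rangle .
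\]
Hence $N_{ij}(z)$ is a polynomial plus $(z-2)^4\langle G_z\Phi_i,\Phi_j\rangle$, and (iv) follows from the properties of $G_z$.
\end{proof}

\section{Variation of the domain and trace formula}\label{sec:trace}

In this section $z$ is real, $M=M_1$, and we move the left endpoint of $\mathcal O$. The following analogue of Hadamard's variational formula has rank one: only the singular point contributes.

\begin{lemma}[Variation of the Green function]\label{lem:had}
For almost every $(x,y)$ and all $a<a'<q\wedge q'$,
\[
G_z^a(x,y)-G_z^{a'}(x,y)=\int_a^{a'}M^b(z,x)\,M^b(z,y^*)\dd b .
\]
\end{lemma}

\begin{proof}
Let $f,g$ be test functions supported in $\{a'<q<h_2\}$. Put $u=G^a_zf$, $v=G_z^{a'}g$ and $\varepsilon=a'-a$. Integrating~\eqref{eq:div} over $\{a'<q<h_2\}$ gives
\[
\langle G^a_zf-G^{a'}_zf,g\rangle=\int_{-\infty}^0|p|\,u(a',p)\,v(a',-p)\dd p .
\]
On $\{a\}\times(-\infty,0)$ we have $u=0$, and also $\partial_qu=0$ by the equation. Lemma~\ref{lem:exp} and Taylor's formula for $\widetilde u$ yield
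\[
|u(a',p)v(a',-p)|\le C|p|^{1/2}\min(\varepsilon^{1/6},\varepsilon^2|p|^{-11/2}).
\]
Rescale $p$ by $\varepsilon^{1/3}$ and let $a,a'\to b$. By dominated convergence and Remark~\ref{rk:param}, the integral divided by $\varepsilon$ tends to $I(0)\Lambda_1(G^b_zf)\Lambda_1(G^b_zg)$, where
\[
I(q)=-\int_\R p\,\phi(q+1,p)\,\phi(q,-p)\dd p .
\]
By~\eqref{eq:div}, $I$ is constant. By parity we may replace $\phi(q+1,p)$ by $\phi(q+1,p)-\phi(q,p)$, so that $I(\infty)=1$ by homogeneity and~\eqref{eq:flux}. Therefore $\partial_b\langle G^b_zf,g\rangle=-\langle M^b,f\rangle\langle M^b,g\rangle$. This gives the claim for rational $a,a'$, and then for all $a,a'$ by monotonicity.
\end{proof}

Let $Z^a(t)=\int k^a_t(x,x)\dd x$, so that $Z^{h_1}(t)=\ee^{-\alpha t}\Tr P^D_t$. The free transition density of $\cK$ on the diagonal is $\frac{\sqrt3}{2\pi t^2}\ee^{-3p^2/t}$, and its integral in $p$ is $(2\sqrt\pi\,t^{3/2})^{-1}$. Mixing the bridges from $(q,p)$ to itself over this Gaussian law of $p$, we obtain the path $q+t^{3/2}\xi(\cdot/t)$, where $\xi$ is a fixed centered Gaussian $\mathcal C^1$ loop on $[0,1]$. Let $\mathbf e=\xi-\min\xi$. Taking the minimum of the path as the variable of integration in place of $q$, we find
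\begin{equation}\label{eq:Z}
Z^a(t)=t\int_a^{h_2}n^b(t)\dd b,
\end{equation}
where
\begin{equation}\label{eq:loop}
n^b(t)=\frac{1}{2\sqrt\pi\,t^{5/2}}\,\E\Big[\exp\Big(-t\int_0^1V(b+t^{3/2}\mathbf e,t^{1/2}\dot{\mathbf e})\Big);\ b+t^{3/2}\max\mathbf e<h_2\Big].
\end{equation}
For $b\ge b_0$ and $v\ge0$ we have $V(b+v,p)\ge V(b_0+v,p)-C$, with $C=\omega^4b_0^2/4$. Hence
\begin{equation}\label{eq:dom}
n^b(t)\le\ee^{Ct}n^{b_0}(t),\qquad b\ge b_0 .
\end{equation}
As $Z^a(t)$ is finite, and bounded for $t\ge1$, it follows that $n^b(t)$ is finite and grows at most exponentially as $t\to\infty$. By dominated convergence it is right-continuous in $b$, and continuous under~\ref{O1}. Thus $n=n^{h_1}$ is the function in~\eqref{eq:defN}. Since $\max\mathbf e\le\|\dot{\mathbf e}\|_2$, Fernique's theorem gives
\begin{equation}\label{eq:nsmall}
n(t)=\frac{\ee^{-\eta_1^2t}}{2\sqrt\pi\,t^{5/2}}\big(1+O(t^2)\big),\qquad t\to0 .
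\end{equation}
So~\eqref{eq:defN} defines an element of $\mathcal N_{\eta_1}$.

\begin{proposition}[Trace formula]\label{prop:trace}
For large $z$, $N_{11}''(z)=\int_0^\infty\ee^{-zt}t^2n(t)\dd t$. Hence $N_{11}$ differs from the function~\eqref{eq:defN} by an affine function. By reflection, the same holds for $N_{22}$.
\end{proposition}

\begin{proof}
Let $\Pi^a(x,y)=G_z^a(x,y)G_z^a(y,x)$, with $\Pi^a=0$ if $a\ge q\wedge q'$. For almost every $(x,y)$, $\Pi^a\to0$ as $a\uparrow q\wedge q'$. Indeed, suppose $q<q'$. If $p<0$, every path starting from $x$ goes below $q$. If $p>0$, every path ending at $x$ does.

By Lemma~\ref{lem:had}, $a\mapsto\Pi^a(x,y)$ is therefore absolutely continuous, and Tonelli's theorem gives, for $a<a'<h_2$,
\[
\iint(\Pi^a-\Pi^{a'})\dd x\dd y=\int_a^{a'}2\langle M^b,G^b_zM^b\rangle\dd b=\int_a^{a'}(N^b_{11})''(z)\dd b .
\]
By the Chapman--Kolmogorov relation, the left-hand side is $\int_0^\infty t\ee^{-zt}(Z^a-Z^{a'})\dd t$. With~\eqref{eq:Z}, we get the claim for almost every $b$. For large $z$, both sides are right-continuous in $b$, by Remark~\ref{rk:param} and~\eqref{eq:dom}.
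\end{proof}

\section{The difference equation}\label{sec:diff}

\subsection{Ladder operators}

For $f\in\mathcal J$, put $f^\sharp=\frac12(Af'-f''')$ and
\[
\mathcal A_f(t)=f(t)\,\partial_q-f'(t)\,\partial_p-\tfrac12f''(t)\,p+f^\sharp(t)\,q .
\]
The commutators of $\cH$ with $\partial_q,\partial_p,p,q$ are respectively $\frac{\omega^4}2q$, $\frac A2p-\partial_q$, $2\partial_p$ and $p$. Since $(f^\sharp)'=\frac{\omega^4}2f$, we get $[\cH,\mathcal A_f(t)]=\partial_t\mathcal A_f(t)$.

On Laplace transforms, multiplication by $t$ becomes $T=-\partial_z$. For an exponential polynomial $g$, we define $g(T)$ on functions holomorphic in a right half-plane by $T^k\ee^{cT}F(z)=(-\partial_z)^kF(z-c)$. Then
\[
g(T)1=g(0),\qquad g(T)(zF)=z\,g(T)F-g'(T)F,\qquad \sh_\kappa(T)=-\Delta_\kappa .
\]
We also have Leibniz's rule: if $g(s+s')=\sum_k a_k(s)b_k(s')$, then $g(T)(F_1F_2)=\sum_k(a_k(T)F_1)(b_k(T)F_2)$. From now on $\operatorname{Re}z$ is large.

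\begin{proposition}[Linear relations]\label{prop:lin}
If $f\in\mathcal J$ and $f(0)=0$, then
\begin{equation}\label{eq:lin}
\mathcal A_f(T)M_j=\sum_i\epsilon_i\big(f(T)N_{ij}\big)M_i+f^\sharp(0)\,h_jM_j .
\end{equation}
\end{proposition}

\begin{proof}
Let $u=\mathcal A_f(T)M_j$. Then $\cH u=\mathcal A_f(T)(zM_j)+(\partial_t\mathcal A_f)(T)M_j=zu$. On $\Gamma^+$, the function $M_j$ and its derivatives in $p$ vanish, and so does $\partial_qM_j$ by the equation. Hence $u\in\mathcal D$. Since $f(T)1=0$ and $f(T)z=-f'(0)$, the expansion~\eqref{eq:M} gives
\begin{align*}
f(T)\partial_qM_j&=\delta_{ij}\epsilon_if'(0)\,\partial_q\partial_p\phi_i+\epsilon_i(f(T)N_{ij})\psi_i+O_*(r_i^{-9/4}),\\
-f'(T)\partial_pM_j&=-\delta_{ij}\epsilon_if'(0)\,\partial_q\partial_p\phi_i+O_*(r_i^{-3/2}),\\
\big(f^\sharp(T)q-\tfrac12f''(T)p\big)M_j&=\delta_{ij}f^\sharp(0)h_j\,\psi_i+O_*(r_i^{-3/2}).
\end{align*}
The most singular terms cancel, and Proposition~\ref{prop:M}(ii) applies.
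\end{proof}

\begin{proposition}[Quadratic relations]\label{prop:quad}
Let $a,b$ be exponential polynomials with $a(0)=b(0)=0$, such that $F_t:s\mapsto a(s)b(t-s)$ belongs to $\mathcal J$ for every $t$. Let $e_{ij}(t)=F_t^\sharp(t)h_i-F_t^\sharp(0)h_j$. Then
\[
Q_{ij}=\sum_l\epsilon_l\big(b(T)N_{il}\big)\big(a(T)N_{lj}\big)-e_{ij}(T)N_{ij}
\]
is a polynomial in $z$.
\end{proposition}

\begin{proof}
Write $F_t=\sum_kg_k(t)\varphi_k$, where $(\varphi_k)$ is a basis of $\{f\in\mathcal J:f(0)=0\}$. Apply $g_k(T)$ to~\eqref{eq:lin} for $\varphi_k$, and sum over $k$. The term in $\partial_q$ disappears because $F_t(t)=0$. Since $\sum_kg_k(s+s')\varphi_k(s)=a(s)b(s')$, Leibniz's rule gives
\[
\big(\mathsf a(T)\partial_p+\mathsf b(T)p+\mathsf c(T)q-\mathsf d(T)h_j\big)M_j=\sum_l\epsilon_l\big(a(T)N_{lj}\big)\,b(T)M_l .
\]
Here $\mathsf a,\mathsf b$ are exponential polynomials, $\mathsf c(t)=F_t^\sharp(t)$ and $\mathsf d(t)=F_t^\sharp(0)$. As $b(0)=0$, we have
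\[
b(T)M_l=\delta_{il}\epsilon_ib'(0)\,\partial_p\phi_i+(b(T)N_{il})\,\phi_i+O_*(r_i^{3/4}).
\]
Differentiate the relation three times in $z$, and set $R=\mathsf a(T)\partial_z^3M_j$. The singular part of~\eqref{eq:M} is affine in $z$. Therefore, for some function $Y(z)$,
\[
\partial_pR=Y\,\partial_p\phi_i+Q_{ij}'''\,\phi_i+O_*(r_i^{3/4}),\qquad \cK R=\mathsf a(T)\partial_z^3\big((z+V)M_j\big)=O_*(r_i^{1/2}).
\]
Apply $\partial_p\cK+\partial_q$ to the first equality, and use the identity $(\partial_p\cK+\partial_q)\partial_p=\partial_p^2\cK$. The term in $Y$ vanishes, and we get
\[
O_*(r_i^{-3/2})=Q_{ij}'''\,\partial_q\phi_i+O_*(r_i^{-9/4}).
\]
Since $\partial_q\phi_i$ is homogeneous of degree $-5/2$, this forces $Q'''_{ij}=0$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:one} and~\ref{thm:two}}

\noindent\textbf{Step 1: the equation}. The characteristic roots of $\mathcal J$ are $\pm\alpha\pm\beta$, so we may take $a=\sh_\alpha$ and $b=\sh_\beta$. Using $\alpha^2-\beta^2=\omega^2$, we compute
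\[
F_t^\sharp(s)=\tfrac{\omega^2}2\big(\sh_\alpha'(s)\sh_\beta(t-s)+\sh_\alpha(s)\sh_\beta'(t-s)\big),\qquad e_{ij}=\epsilon_i\eta_i\sh_\alpha-\epsilon_j\eta_j\sh_\beta .
\]
The left-hand side of~\eqref{eq:matrix} is thus $Q-\boldsymbol\eta^2\mathsf E$, a matrix of polynomials. To identify it, let $z\to+\infty$. By Proposition~\ref{prop:trace} there are constants $b_i$ such that, for $\kappa\in\{\alpha,\beta\}$,
\[
\Delta_\kappa N_{ii}=\sqrt{z+\eta_i^2}+b_i+O(z^{-3/2}).
\]
For $i\ne j$, Bernstein's theorem shows that $N_{ij}$ is the Laplace transform of a positive measure, so $\Delta_\kappa N_{ij}=O(1/z)$. The off-diagonal polynomials therefore tend to $0$ and vanish. The diagonal ones are
\[
\epsilon_i\big(z+2b_i\sqrt{z+\eta_i^2}+b_i^2\big)+o(1).
\]
Hence $b_i=0$ and they equal $\epsilon_iz$. This proves~\eqref{eq:matrix}, and~\eqref{eq:kdv} under~\ref{O1}.

Since $b_i=0$, $N_{ii}$ differs from~\eqref{eq:defN} by a constant. So does $N_{12}$ from $N_{21}$, because both are bounded at $+\infty$ and have the same second derivative. Additive constants affect neither~\eqref{eq:matrix} nor Propositions~\ref{prop:lin} and~\ref{prop:quad}, and we remove them. With Proposition~\ref{prop:M}(iv), this proves Theorem~\ref{thm:two} and Theorem~\ref{thm:one}(ii). In the next two steps, \ref{O1} holds.

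\medskip\noindent\textbf{Step 2: uniqueness}. Let $N+\widehat g\in\mathcal N_\eta$ be another solution of~\eqref{eq:kdv}. Subtracting the two equations gives
\[
\widehat{\sh_\alpha g}+\widehat{\sh_\beta g}=\rho\;\widehat{\sh_\beta g},\qquad \rho=1-\frac{\Delta_\alpha N-\eta}{\Delta_\beta(N+\widehat g)+\eta}.
\]
The numerator and denominator are $\sqrt z+O(1)$, so $|\rho|\le1/2$ on a line $\operatorname{Re}z=c$ with $c$ large. By Plancherel's theorem,
\[
\|\ee^{-ct}(\sh_\alpha+\sh_\beta)g\|_2\le\tfrac12\|\ee^{-ct}\sh_\beta g\|_2<\infty .
\]
Now $\sh_\alpha(t)\ge t$, and $\sh_\beta(t)\ge-t/\pi$ whether $\beta$ is real or imaginary. Thus $\sh_\alpha+\sh_\beta$ is positive and at least $|\sh_\beta|$. Hence $g=0$.

\medskip\noindent\textbf{Step 3: the series}. The formula for the trace is~\eqref{eq:Z}. The exponent in~\eqref{eq:loop} is a polynomial in $s=\sqrt t$. When $s$ moves in $\mathbb C$ near $s_0\ge0$, it changes by at most $C|s-s_0|(1+\|\dot{\mathbf e}\|_2^2)$. At $s_0$, the expectation stays finite if we add $\varepsilon\|\dot{\mathbf e}\|_2^2$ to the exponent. For $s_0=0$ this is Fernique's theorem, and for $s_0>0$ it is the finiteness of $n$ for a slightly smaller $\gamma$. So the expectation is holomorphic in $s$ near $[0,\infty)$, and~\eqref{eq:nsmall} gives $c_0=1$, $c_1=0$.

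By Watson's lemma, $\Delta_\alpha N-\eta$ and $\Delta_\beta N+\eta$ have the asymptotic expansions $\sum_ju_jz^{(1-j)/2}$ and $\sum_jw_jz^{(1-j)/2}$. Inserting them in~\eqref{eq:kdv} yields the stated relations. In the $k$-th one, $c_k$ has the coefficient $-\Gamma(\frac{k-1}2)/\sqrt\pi\neq0$. \qed

\section{The transition density}\label{sec:dens}

This section contains the proof of Theorem~\ref{thm:dens}. We write $M=M_1$.

\medskip\noindent\textbf{Step 1: the equation}. By Proposition~\ref{prop:M}(iii) and Bernstein's theorem, $M$ is the Laplace transform in $t$ of a positive measure $m$ on $\R\times D$, carried by $\{t\ge0\}$. It solves $\partial_tm=\cH m$ on $\R\times D$. By hypoellipticity, $m$ is a smooth function. Inverting the Laplace transform in~\eqref{eq:lin}, we get for $f\in\mathcal J$ with $f(0)=0$,
\[
\big(\mathcal A_f(t)-f^\sharp(0)h\big)m(t,x)=\pf\int_0^tf(s)n(s)m(t-s,x)\dd s .
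\]
For $f=f_t$ the derivatives disappear, and this is~\eqref{eq:volterra}. Next, take $a'=h$ and let $a\to-\infty$ in Lemma~\ref{lem:had}. Laplace inversion and~\eqref{eq:gauge} give~\eqref{eq:recon}.

\medskip\noindent\textbf{Step 2: explicit barriers}. Given a smooth function $c(t)$, let $\varsigma$ solve $\varsigma''=c\varsigma$, $\varsigma(0)=0$, $\varsigma'(0)=1$. For small $t$, put $\theta=\varsigma'/\varsigma$ and
\[
m_c(t,x)=\frac{\phi(\bar q,p+3\theta\bar q)}{2\sqrt\pi\,\varsigma^{5/2}}\exp\Big(-\theta p^2-\big(3\theta^2-\tfrac32c\big)\bar qp-\big(3\theta^3-\tfrac34c'\big)\bar q^2\Big).
\]
From $\theta'=c-\theta^2$, $\cK\phi=0$ and $3q\partial_q\phi+p\partial_p\phi=\phi/2$, a direct computation gives
\[
\partial_tm_c=(\cK-V_c)m_c,\qquad V_c=\tfrac52cp^2+\big(\tfrac94c^2-\tfrac34c''\big)\bar q^2 .
\]
Fix $L$ large, let $t_1$ be small, and take $c_\pm(t)=A/10\mp L(t_1^2-t^2)$. Then $V_{c_+}\le V\le V_{c_-}+L$ for $t\le t_1$. Thus $m_+=m_{c_+}$ is a supersolution and $m_-=\ee^{-Lt}m_{c_-}$ a subsolution of $\partial_t-\cH$. Both vanish on $\Gamma^+$, and
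\begin{equation}\label{eq:gauss}
0\le\widetilde m_\pm\le Ct^{-9/4}\ee^{-(p^2/t+\bar q^2/t^3)/C}.
\end{equation}
By Itô's formula and~\eqref{eq:gauge}, for $\varepsilon+t\le t_1$,
\[
m_-(\varepsilon+t)\le K_tm_-(\varepsilon),\qquad K_tm_+(\varepsilon)\le m_+(\varepsilon+t).
\]
Let $\varphi\ge0$ be a test function. The Laplace transform of $t\mapsto\langle K_tm_\pm(\varepsilon),\varphi\rangle$ is $\langle m_\pm(\varepsilon),G_z\varphi\rangle$. By a dilation, Lemma~\ref{lem:exp} and~\eqref{eq:gauss}, it tends as $\varepsilon\to0$ to $\kappa\Lambda_1(G_z\varphi)=\kappa\langle M,\varphi\rangle$. Here $\kappa=\langle m_0(1),\phi_1\rangle$, and $m_0$ corresponds to $c=0$. The continuity theorem for Laplace transforms then yields
\begin{equation}\label{eq:sandwich}
m_-\le\kappa m\le m_+\qquad\text{on }(0,t_1]\times D .
\end{equation}

\noindent\textbf{Step 3: small times}. We first check that $\kappa=1$. Multiply~\eqref{eq:sandwich} by $\ee^{-zt}$, integrate over $(0,t_1)$, and let $x\to x_1$ along a dilation orbit. The omitted times contribute at most $t_1^{-1}|\partial_zM|=O(r_1^{-1/2})$ to $M$. Comparing the terms of degree $-5/2$, we find $\kappa\,\partial_q\phi_1=\int_0^\infty m_0\dd t$. At the point $(h,1)$, both $\partial_q\phi_1=-\partial_p^2\phi_1$ and this integral equal $\frac14\sqrt{6/\pi}$. So $\kappa=1$.

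Now take $t=t_1\to0$ in~\eqref{eq:sandwich}. For both signs, $c_\pm=A/10$, $c_\pm'=O(t)$ and $\theta=1/t+At/30+O(t^3)$. Also $\phi(\bar q,v)\sim\sqrt{6v/\pi}$ as $v\to+\infty$. This gives~\eqref{eq:small}.

\medskip\noindent\textbf{Step 4: uniqueness}. Fix $x$, and let $m_1$ be another solution. For small $t$, $m(t)>0$, and $f_t>0$ on $(0,t)$ because $f_t(ts)/t\to s(1-s)^2$ in $\mathcal C^2$. The ratio $\rho=m_1/m$ is continuous near $0$, with $\rho(0)=1$, and
\[
\int_0^tf_t(s)n(s)m(t-s)\big(\rho(t-s)-\rho(t)\big)\dd s=0 .
\]
So the maximum of $\rho$ on a small interval $[0,t_1]$ cannot be reached for the first time at some $t>0$. The same holds for its minimum, and $\rho=1$ there.

Suppose now that $d=m_1-m$ vanishes on $[0,t_2]$, with $t_2>0$, but not on any $[0,t_2+\delta]$. Let $t$ maximize $|d|$ on $[0,t_2+\delta]$, with $d(t)>0$ say. For small $\delta$, $f_t\ge0$ on $[0,\delta]$, and
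\[
\ell_t\,d(t)=\pf\int_0^\delta f_t(s)n(s)d(t-s)\dd s\le d(t)\,\pf\int_0^\delta f_t(s)n(s)\dd s .
\]
The last finite part tends to $-\infty$ as $\delta\to0$, while $\ell_t$ remains bounded. This is a contradiction. \qed

\section{The Kolmogorov operator on an interval}\label{sec:P3}

We finally prove Theorem~\ref{thm:P3}. Here $\alpha=\beta=0$, $\boldsymbol\eta=0$, and $\mathcal J$ consists of the cubic polynomials. By reflection, $N_{11}=N_{22}$.

\medskip\noindent\textbf{Step 1: the differential equation}. Define $w=N_{11}'-N_{12}'$. Equation~\eqref{eq:matrix} says that $N_{11}'+N_{12}'=z/w$. Proposition~\ref{prop:quad} with $a(s)=s^2$ and $b(s)=s$, for which $F_t^\sharp=3$, shows that
\[
Q_{12}=N_{12}'N_{11}''-N_{11}'N_{12}''+3N_{12}=\frac{zw'}{w}-\frac12+3N_{12}
\]
is a polynomial. By complete monotonicity, $N_{12}^{(k)}=O(z^{-k})$ at $+\infty$. So $Q_{12}$ is bounded there, hence constant. Differentiating gives the equation in~\eqref{eq:P3}.

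\medskip\noindent\textbf{Step 2: the value at the origin}. The functions $w$ and $z/w$ are real and holomorphic on $(-\lambda_0,\infty)$, and equivalent to $\sqrt z$ at $+\infty$. They are therefore positive on $(0,\infty)$. By Landau's theorem, the Laplace integral defining $N_{12}$ converges up to its first singularity $-\lambda_0$, so $N_{12}'(0)<0$. It follows that $w(0)\ge-2N'_{12}(0)>0$.

Write $w=\sqrt z\,\ee^{2v(\varrho)}$ with $\varrho=4z^{3/4}/\sqrt3$. Then
\[
v''+\frac{v'}\varrho=\frac12\sinh2v,\qquad v(\infty)=0,\qquad v=-\frac13\log\varrho+O(1)\quad\text{as }\varrho\to0 .
\]
These conditions have at most one real solution: the absolute value of the difference of two solutions is a bounded convex function of $\log\varrho$ which vanishes at $+\infty$. We now use the connection formula of McCoy, Tracy and Wu~\cite{MTW}, see also~\cite{Wid}. For $0<\nu<1$, the equation has a real solution on $(0,\infty)$ which is equivalent to $\frac2\pi\sin(\frac{\pi\nu}2)\mathrm K_0(\varrho)$ at infinity, with $\mathrm K_0$ the modified Bessel function, and which satisfies
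\[
\ee^{-v(\varrho)}\sim2^{-3\nu}\,\frac{\Gamma(\frac{1-\nu}2)}{\Gamma(\frac{1+\nu}2)}\,\varrho^\nu\qquad\text{as }\varrho\to0 .
\]
Our function is the case $\nu=1/3$, and this gives the value of $w(0)$. The equation then determines the Taylor coefficients of $\log w$ successively.

\medskip\noindent\textbf{Step 3: the spectrum}. By~\eqref{eq:Z} and~\eqref{eq:loop}, the trace is $Z(t)=\frac1{2\sqrt\pi}\E[(t^{-3/2}-\max\mathbf e)_+]$, and $n=-\frac23Z'$ almost everywhere. Proposition~\ref{prop:trace} becomes
\[
N_{11}''(z)=\frac23\int_0^\infty\partial_t(t^2\ee^{-zt})\,Z(t)\dd t .
\]
Let $\mu_\lambda$ be the algebraic multiplicity of $\lambda\in\Sigma$. As the semigroup is of trace class, for each $c$ we have $Z(t)=\sum_{\operatorname{Re}\lambda\le c}\mu_\lambda\ee^{-\lambda t}+O(\ee^{-ct})$ when $t\to\infty$. Hence the poles of $w+z/w=2N_{11}'$ are exactly the points $-\lambda$, with principal parts $-\frac43\mu_\lambda\lambda\,(z+\lambda)^{-2}$. Since $w(0)\ne0$, these points are the zeros and poles of $w$.

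At such a point $z_0$, let $k\in\mathbb Z\setminus\{0\}$ be the order of $w$. The left-hand side of~\eqref{eq:P3} is equivalent to $-kz_0(z-z_0)^{-2}$. This forces $|k|=2$ and $w+z/w\sim\frac43z_0(z-z_0)^{-2}$, so that $\mu_\lambda=1$. At $-\lambda_0$, both $N_{11}$ and $N_{12}$ have positive residues. So $z/w$ has a pole there, and $w$ has a zero. It is the closest to the origin by Proposition~\ref{prop:spec}.

Finally, by scaling, the probability in~\eqref{eq:ball} equals $\PP_{(1/2,0)}(\tau>\varepsilon^{-2/3}/2)$, and Proposition~\ref{prop:spec} gives the limit. \qed

\end{document}
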